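\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ex}{\mathop{\mathbb{E}}}
\newcommand{\U}{\mathsf{U}}
\DeclareMathOperator{\prank}{prank}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Sym}{Sym}

\title{The M\"obius function and linear equations in irreducible polynomials over $\F_q[t]$ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

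\begin{document}
\maketitle

\begin{abstract}
We show that the M\"obius function of $\F_q[t]$ has correlation $O(\exp(-n^c))$, on polynomials of degree $n$, with every classical or non-classical polynomial phase of bounded degree. The field is fixed and arbitrary. It follows that the M\"obius function is Gowers uniform of every order, and that the Green--Tao--Ziegler asymptotic formula for linear equations in primes holds in $\F_q[t]$ for every $q$. The proof rests on two results about partition rank. A symmetric form of low rank over $\F_p$ lifts to a symmetric form of low rank over $\Z_p$, and a form has low rank if many of its dilates are close to one another.
\end{abstract}

\section{Introduction}

Fix a power $q$ of a prime $p$ and put $R=\F_q[t]$. We write $G_n$ for the additive group of polynomials of degree less than $n$, and $M_n$ for the set of monic polynomials of degree $n$. The letter $\pi$ denotes a monic irreducible, and $|f|=q^{\deg f}$. We start with the objects that we shall compare.

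\begin{defin}
The \emph{M\"obius function} $\mu(f)$ equals $(-1)^j$ if $f$ is a unit times a product of $j$ distinct monic irreducibles, and $0$ otherwise. The \emph{von Mangoldt function} $\Lambda(f)$ equals $\deg\pi$ if $f$ is a unit times a positive power of $\pi$, and $0$ otherwise.

A map $P$ between abelian groups is a \emph{polynomial of degree at most $k$} if $\Delta_{h_1}\cdots\Delta_{h_{k+1}}P=0$ for all $h_1,\dots,h_{k+1}$, where $\Delta_hP(x)=P(x+h)-P(x)$. When $P$ maps $G_n$ to $\T=\mathbb R/\Z$, we call $e(P)=\exp(2\pi iP)$ a \emph{polynomial phase}.
\end{defin}

Polynomial phases include the functions $\chi(Q(f))$, where $\chi$ is an additive character of $\F_q$ and $Q$ is a polynomial in the coefficients of $f$. When $k\ge p$ there are further, \emph{non-classical}, phases. By a theorem of Tao and Ziegler~\cite{TZ}, the two kinds together account for all functions of large Gowers norm on $G_n$.

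Over the integers, Green, Tao and Ziegler~\cite{GTlinear,GTmobius,GTZ} proved that $\mu$ is Gowers uniform and counted the prime values of every system of affine forms of finite complexity. In $\F_q[t]$, the circle method goes back to Hayes~\cite{Hayes}. L\^e~\cite{Le} proved the analogue of the Green--Tao theorem, which gives the existence of patterns but not their asymptotic number. Bienvenu and L\^e~\cite{BL} bounded the correlation of $\mu$ with linear phases and, for odd $q$, with quadratic phases. Phases of degree $k<p$ have been treated by Meilin and, with a power saving over prime fields, by Mili\'cevi\'c and Ran\dj{}elovi\'c~\cite{MR}.\footnote{These last two works are described from memory. None of our proofs depends on them.} Geometric methods reach even patterns such as twin primes, but they need $q\to\infty$~\cite{BS} or $q$ large in terms of $p$~\cite{SS}. To our knowledge the following has remained open for general $q$, and in particular for $q=2$.

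\begin{prob}\label{problem}
For an arbitrary fixed $q$, show that $\mu$ is Gowers uniform of every order, and find the asymptotic number of irreducible values of a system of affine forms of finite complexity.
\end{prob}

We solve Problem~\ref{problem}. The main estimate is the following.

\begin{theorem}\label{mobius}
For all $q$ and $k$ there are $c,C>0$ such that every polynomial $P\colon G_{n+1}\to\T$ of degree at most $k$ satisfies
\[\Big|\ex_{f\in M_n}\mu(f)e(P(f))\Big|\le C\exp(-n^c).\]
\end{theorem}

\begin{corollary}\label{uniform}
For all $q$ and $k$ we have $\|\mu\|_{\U^k(G_n)}\to0$ as $n\to\infty$.
\end{corollary}

An \emph{affine form} on $R^d$ is a map $\psi=\dot\psi+\psi(0)$, where $\dot\psi\colon R^d\to R$ is $R$-linear. A system of affine forms has \emph{finite complexity} if the linear parts are non-zero and pairwise non-proportional over $\F_q(t)$.

\begin{theorem}\label{primes}
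Let $q$ be arbitrary and let $\psi_1,\dots,\psi_m$ be a system of finite complexity on $R^d$. Then
\[\lim_{n\to\infty}\ex_{x\in G_n^d}\prod_{i=1}^m\Lambda(\psi_i(x))=\prod_\pi\beta_\pi,\qquad
\beta_\pi=\Big(1-\frac1{|\pi|}\Big)^{-m}\mathop{\mathbb P}_{x\in(R/\pi)^d}\big(\pi\nmid\psi_1(x)\cdots\psi_m(x)\big).\]
\end{theorem}

The product converges because $\beta_\pi=1+O(|\pi|^{-2})$. For example, the forms $x+cy$ with $c\in G_j$ have positive local factors, so we obtain an asymptotic count for the patterns in L\^e's theorem. The saving in Theorem~\ref{mobius} is weaker than the power saving available in high characteristic, and we obtain no rate in Corollary~\ref{uniform} or Theorem~\ref{primes}.

\medskip
\noindent\textbf{Outline of the proof.} Suppose that $\mu$ correlates with $e(P)$, and let $\alpha$ be the symmetric $k$-linear form $\Delta_{h_1}\cdots\Delta_{h_k}P$. Vaughan's identity shows that many of the \emph{dilates}
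\[\alpha_a(b_1,\dots,b_k)=\alpha(ab_1,\dots,ab_k)\]
are close to each other in partition rank. One would like to deduce that $\alpha$ has low rank, and then to replace $P$ by polynomials of lower degree. For $k\ge p$ there is an obstacle at each step.

First, the natural way to use the dilates is to differentiate $k$ times in $a$. If $\alpha$ is a linear function of the product $b_1\cdots b_k$, this produces a factor $k!=0$. We use the derivatives of all orders instead, together with the multiplicativity of $a\mapsto a\otimes\dots\otimes a$.

\begin{theorem}\label{dilates}
For all $q$ and $k\ge2$ there is $C$ with the following property. Let $r\ge2$ and $Cr\le d\le2l$. Let $\alpha$ be a $k$-linear form on $G_{d+l}$, and for $a\in G_d$ regard $\alpha_a$ as a form on $G_l$. Suppose that $S\subseteq G_d$ has density at least $p^{-r}$ and that $\prank(\alpha_a-\alpha_{a'})\le r$ for all $a,a'\in S$. Then $\prank\alpha\le r^C$.
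\end{theorem}

Second, we cannot recover the top part of $P$ as $\alpha(f,\dots,f)/k!$. Division by $k!$ is possible $p$-adically, but this requires a lift of $\alpha$ that is both symmetric and of low rank. Lifting the coefficients gives only the first property, and lifting a decomposition gives only the second.

\begin{theorem}\label{lifting}
For every $k\ge2$ there is $C$ with the following property. Let $r\ge2$ and let $\alpha$ be a symmetric $k$-linear form on $\F_p^N$ with $\prank\alpha\le r$. Then $\alpha$ is the reduction of a symmetric $k$-linear form on $\Z_p^N$ whose partition rank over $\Z_p$ is at most $r^C$.
\end{theorem}

The polynomials of lower degree produced in this way live on a $p$-adic cover of $G_n$. We do not try to bring them back down. We prove Theorem~\ref{mobius} for all polynomials on the cover, which makes the induction close.

\medskip
\noindent\textbf{Comparison with~\cite{Mil}.} The proof of Theorem~\ref{lifting} adapts the method that Mili\'cevi\'c~\cite{Mil} developed for the $\U^5$ and $\U^6$ inverse theorems in $\F_2^n$. He replaces the factors in a decomposition of a form by slices of that form, so that they inherit its symmetries. He then regularizes the factors in a way that respects these symmetries, and compares coefficients. Lemma~\ref{slices} is a version of his first step. Our regularity lemma, Lemma~\ref{regularity}, asks for less than his: it removes only the relations that are present at the outset. This keeps the bounds polynomial for any number of variables. Related slicing arguments appear in~\cite{Karam,BDLZ}, and a qualitative structure theorem for classical symmetric forms is in~\cite{TZ}. Passing to a larger group to gain polynomials is a familiar device, see~\cite{JST}. The use of Vaughan's identity follows~\cite{GTmobius,BL}, and Section~\ref{secprimes} follows the scheme of~\cite{GTlinear}, with a Cauchy--Schwarz argument in the style of~\cite{CFZ}.

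\section{Preliminaries}

\noindent\textbf{Notation.} Implied constants may depend on $q$ and $k$. Subspaces and multilinear forms are taken over $\F_p$ unless we say otherwise. We put $[k]=\{1,\dots,k\}$ and $x_I=(x_i)_{i\in I}$. A \emph{slice} of a form is obtained by fixing some of its arguments. Slices of symmetric forms are symmetric.

For $k\ge2$, the \emph{partition rank} $\prank\alpha$ of a $k$-linear form is the least number of products $\beta(x_I)\gamma(x_{[k]\setminus I})$ of multilinear forms, with $\emptyset\ne I\subsetneq[k]$, that sum to $\alpha$. The same definition applies over $\Z_p$. The \emph{bias} of $\alpha$ is $\ex_xe(\alpha(x)/p)$. It equals the probability that $\alpha(x_1,\dots,x_{k-1},\cdot)$ is the zero map.

Partition rank is subadditive, and it does not increase when linear maps are applied to the arguments. If $\alpha'$ is the restriction of $\alpha$ to a product of subspaces of codimensions $c_1,\dots,c_k$, then
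\begin{equation}\label{restrict}
\prank\alpha'\le\prank\alpha\le\prank\alpha'+c_1+\dots+c_k.
\end{equation}
To see this, write the $i$th argument as its projection to the subspace plus a combination of $c_i$ fixed vectors.

For a finite abelian group $G$, the Gowers norm of $g\colon G\to\mathbb C$ is defined by
\[\|g\|_{\U^s(G)}^{2^s}=\ex_{x,h_1,\dots,h_s}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}g(x+\omega\cdot h),\]
where $\mathcal C$ is complex conjugation. We use the Gowers--Cauchy--Schwarz inequality, and the fact that $|\ex g\,e(P)|\le\|g\|_{\U^s}$ when $\deg P<s$. We also use Chevalley's theorem: a system of polynomial equations over $\F_p$ that is satisfied by $0$ has another solution if the number of variables exceeds the sum of the degrees. Four further results are quoted.

\begin{theorem}[Janzer~\cite{Janzer}, Mili\'cevi\'c~\cite{MilRank}]\label{rank}
If $k\ge2$ and a $k$-linear form $\alpha$ has $\bias\alpha\ge\delta>0$, then $\prank\alpha\ll\log^{O(1)}(3/\delta)$.
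\end{theorem}

\begin{theorem}[Tao and Ziegler~\cite{TZ}]\label{inverse}
For all $s\ge1$ and $\delta>0$ there is $\varepsilon=\varepsilon(p,s,\delta)>0$ such that, if $g\colon\F_p^N\to\mathbb C$ has $|g|\le1$ and $\|g\|_{\U^s}\ge\delta$, then $|\ex g\,e(P)|\ge\varepsilon$ for some polynomial $P\colon\F_p^N\to\T$ of degree less than $s$. Also, a polynomial $\F_p^N\to\T$ of degree at most $k$ takes its values in a coset of $p^{-k}\Z/\Z$.
\end{theorem}

\begin{theorem}[Bienvenu and L\^e~\cite{BL}]\label{linear}
For every $\varepsilon>0$ and every character $\chi$ of $G_n$, we have $|\ex_{f\in G_n}\mu(f)\chi(f)|\ll_\varepsilon q^{(-1/4+\varepsilon)n}$.
\end{theorem}

The same bound holds for averages over $M_n$, since the leading coefficient can be detected by characters.

\begin{theorem}[Dodos and Kanellopoulos~\cite{DK}]\label{model}
For all $s\ge2$ and $\varepsilon>0$ there is $\eta>0$ with the following property. If $G$ is a finite abelian group and $0\le g\le\nu$ on $G$, where $\|\nu-1\|_{\U^{2s}}\le\eta$, then there is $g_0\colon G\to[0,1]$ with $\|g-g_0\|_{\U^s}\le\varepsilon$.
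\end{theorem}

\section{Lifting low partition rank decompositions}

In this section we prove Theorem~\ref{lifting}. Put $V=\F_p^N$. Implied constants depend only on $k$. We first make the factors symmetric.

\begin{lemma}\label{slices}
Let $\alpha$ be a symmetric $k$-linear form with $\prank\alpha\le r$, where $r\ge2$. There is a set of $r^{O(1)}$ symmetric forms, each in fewer than $k$ variables, such that $\alpha$ is a linear combination of products of these forms over partitions of $[k]$.
\end{lemma}

\begin{proof}
We maintain spaces $W_I$ of multilinear forms in $x_I$, for $\emptyset\ne I\subsetneq[k]$, such that $\alpha$ is a linear combination of products $\prod_{I\in\mathcal P}w_I$, where $\mathcal P$ is a partition of $[k]$ and $w_I\in W_I$. Let $s=\sum_I\dim W_I$. Initially $s\le2r$. We treat the sets $I$ in order of non-increasing size. Once $I$ has been treated, $W_I$ will consist of symmetric forms.

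To treat $I$, collect the products that have $I$ as a block, and write
\[\alpha=\sum_{i=1}^j\beta_i(x_I)\gamma_i(x_{[k]\setminus I})+\alpha'.\]
Here $\beta_i\in W_I$, each $\gamma_i$ is a combination of products over partitions of $[k]\setminus I$, and no product in $\alpha'$ has $I$ as a block. Take $j$ minimal. Then $j\le s$ and the $\gamma_i$ are linearly independent, so there are points $y_1,\dots,y_j$ at which the matrix $(\gamma_i(y_{i'}))$ is invertible. Hence each $\beta_i$ is a linear combination of the forms $\alpha(\cdot,y_{i'})$ and $\alpha'(\cdot,y_{i'})$.

The form $\alpha(\cdot,y_{i'})$ is symmetric. A product in $\alpha'$ with a block $J\supsetneq I$ contributes a multiple of a slice of a form in $W_J$. This slice is symmetric, as $J$ has been treated. Every other product in $\alpha'$ contributes a product of slices, each depending on a proper subset of the variables $x_I$.

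Replace $W_I$ by the span of the symmetric slices just found, and add the remaining slices to the appropriate spaces $W_K$ with $K\subsetneq I$. The new spaces still represent $\alpha$, and those treated earlier have not changed. The total dimension is now at most $s+j(s+1)\le(s+1)^2$. There are fewer than $2^k$ steps.
\end{proof}

To compare coefficients we distinguish formal products from their values. A \emph{system of height $a$} is a sequence $W=(W_1,\dots,W_a)$, where $W_j$ is a space of symmetric $j$-linear forms on $V$. Its \emph{size} is $\sum_j\dim W_j$. Let $F(W)$ be the commutative $\F_p$-algebra generated by symbols $w[I]$, for $I\subseteq[k]$ with $1\le|I|\le a$ and $w\in W_{|I|}$. The symbols are linear in $w$, and $w[I]w'[J]=0$ whenever $I\cap J\ne\emptyset$.

This algebra is graded by the subsets $S$ of $[k]$. Once bases of the $W_j$ are chosen, the piece $F(W)_S$ has a basis of monomials $\prod_{I\in\mathcal P}w_I[I]$, with $\mathcal P$ a partition of $S$ and each $w_I$ a basis vector. The group $\Sym_k$ permutes these monomials by $\tau(w[I])=w[\tau I]$.

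Sending $w[I]$ to $w(x_I)$ defines a graded homomorphism $\ev$ into the direct sum, over $S$, of the spaces of multilinear forms in $x_S$. There too, products with overlapping variables are declared to be zero. The map $\ev$ commutes with $\Sym_k$ because the forms in $W$ are symmetric.

\begin{lemma}[Weak regularity]\label{regularity}
Let $W$ be a system of height $a<k$ and size $s$. There are a system $W'$ of height $a$ and size $(s+2)^{O(1)}$, and a graded $\Sym_k$-equivariant algebra homomorphism $\theta\colon F(W)\to F(W')$, such that $\ev\circ\,\theta=\ev$ and $\ker\theta=\ker\ev$.
\end{lemma}

\begin{proof}
We use induction on $a$, the case $a=0$ being trivial. Let $K$ be the kernel of $\ev$ on $F(W)$.

\medskip\noindent\textbf{Step 1. The forms that take part in relations.} Let $\xi\in K\cap F(W)_S$ and let $I\subseteq S$ have size $a$. Write
\[\xi=\sum_w w[I]H_w+\xi',\]
where $w$ runs over a basis of $W_a$, $H_w\in F(W)_{S\setminus I}$, and no monomial in $\xi'$ has $I$ as a block. For $y\in V^{S\setminus I}$ consider the form
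\begin{equation}\label{contraction}
\sum_w\ev(H_w)(y)\,w\in W_a.
\end{equation}
It does not depend on the basis. Let $D$ be the span of the forms~\eqref{contraction} over all $\xi$, $I$ and $y$, and choose a basis $d_1,\dots,d_j$ of $D$ from among them.

Since $\ev\xi=0$, the form~\eqref{contraction} equals $-\ev(\xi')(\cdot,y)$. Every block in $\xi'$ has size at most $a$ and differs from $I$, so it meets $I$ in fewer than $a$ elements. Thus each $d_i$ is a combination of products of at most $2^ks$ different slices, all in fewer than $a$ variables. Let $W^+$ be the system of height $a-1$ spanned by $W_1,\dots,W_{a-1}$ and these slices. It has size at most $s+2^ks^2$, and $d_i=\ev\eta_i$ for some $\eta_i\in F(W^+)_{[a]}$.

\medskip\noindent\textbf{Step 2. The other forms are free.} Extend $d_1,\dots,d_j$ to a basis of $W_a$ by forms $e_1,e_2,\dots$. Let $F_0$ be the subalgebra generated by the symbols from $D,W_1,\dots,W_{a-1}$. We claim that $K\cap F_0$ generates the ideal $K$.

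In the chosen basis, the fact that~\eqref{contraction} lies in $D$ for every $y$ says that $H_{e_i}\in K$. Thus $K$ is preserved by taking the coefficient of any symbol $e_i[I]$. Write a homogeneous $\xi\in K$ as $\sum_{\mathfrak m}\mathfrak m\,\xi_{\mathfrak m}$, where $\mathfrak m$ runs over monomials in the symbols $e_i[I]$, and $\xi_{\mathfrak m}\in F_0$ has the complementary grade. Let $\mathfrak m$ have the most factors subject to $\xi_{\mathfrak m}\ne0$. Taking the coefficients of its factors in turn leaves exactly $\xi_{\mathfrak m}$, so $\xi_{\mathfrak m}\in K$. Subtracting $\mathfrak m\,\xi_{\mathfrak m}$ and repeating proves the claim.

\medskip\noindent\textbf{Step 3. The homomorphism.} The induction hypothesis gives $\theta^+\colon F(W^+)\to F(W'')$. Let $W'$ be $W''$ with the span of the $e_i$ added in degree $a$. For $|I|=a$ choose $\tau_I\in\Sym_k$ mapping $[a]$ onto $I$, and define
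\[\theta(e_i[I])=e_i[I],\qquad\theta(d_i[I])=\theta^+(\tau_I\eta_i),\qquad\theta(w[J])=\theta^+(w[J])\quad(|J|<a).\]
As $d_i$ is symmetric, a different choice of $\tau_I$ changes $\tau_I\eta_i$ by an element of $\ker\ev=\ker\theta^+$. So $\theta(d_i[I])$ is independent of this choice, and $\theta$ is equivariant. It is graded, and $\ev\circ\,\theta=\ev$.

On $F_0$ we have $\theta=\theta^+\circ\iota$, where $\iota\colon F_0\to F(W^+)$ substitutes $\tau_I\eta_i$ for $d_i[I]$. Since $\iota$ preserves values, $\theta$ vanishes on $K\cap F_0$. By Step 2 it vanishes on $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lifting}]
By Lemma~\ref{slices}, $\alpha=\ev\xi$ for some $\xi\in F(W)_{[k]}$, where $W$ has height $k-1$ and size $r^{O(1)}$. Take $\theta$ and $W'$ from Lemma~\ref{regularity}. For every $\tau\in\Sym_k$ we have $\ev(\xi-\tau\xi)=0$, so $\theta\xi$ is invariant under $\Sym_k$. Its coefficients in the monomial basis are therefore constant on orbits.

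Lift these coefficients to $\{0,\dots,p-1\}$. Lift each basis form of $W'$ by doing the same to its entries, which preserves symmetry. Evaluating the lifted expression gives a symmetric form on $\Z_p^N$ that reduces to $\alpha$. It is a sum of $r^{O(1)}$ products, each with at least two factors.
\end{proof}

\section{Dilates of multilinear forms}

This section contains the proof of Theorem~\ref{dilates}. Let $A$ be the commutative ring $R\otimes_{\F_p}\dots\otimes_{\F_p}R$, with $k$ factors. A $k$-linear form $\phi$ on $R$ is a linear functional on $A$, and for $\xi\in A$ we write $\phi\cdot\xi$ for the form $\eta\mapsto\phi(\xi\eta)$. For $u\in R$ and $I\subseteq[k]$, let $u^{\otimes I}$ be the tensor with $u$ in the places of $I$ and $1$ elsewhere. We abbreviate $u^{\otimes[k]}$ to $u^{\otimes k}$. Note that $(uv)^{\otimes I}=u^{\otimes I}v^{\otimes I}$.

Extend $\alpha$ to a form on $R$ in any way, so that $\alpha_a=\alpha\cdot a^{\otimes k}$. Let $\|\phi\|_j$ be the partition rank of the restriction of $\phi$ to $G_j$, and put $\|\phi\|=\|\phi\|_l$. If $u_1,\dots,u_k$ are non-zero and have degree at most $m$, then
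\begin{equation}\label{cancel}
\big|\,\|\phi\cdot(u_1\otimes\dots\otimes u_k)\|-\|\phi\|\,\big|\ll m.
\end{equation}
Indeed, by~\eqref{restrict} both ranks are within $O(m)$ of the rank of $\phi$ on $\prod_iu_iG_{l-m}$.

The first lemma passes from a dense set to a whole space.

\begin{lemma}\label{spread}
For $0<\delta\le1$ there is a positive integer $m\ll1+\log(1/\delta)$ with the following property. Let
\[L(h)=\sum_{\emptyset\ne I\subseteq[k]}\phi_I\cdot h^{\otimes I}\]
for some forms $\phi_I$, and let $\rho\ge1$. Suppose that $\|L(h+h')-L(h)-L(h')\|\le\rho$ for all $h,h'\in G_D$, and that $\|L(h)\|\le\rho$ on a set $B\subseteq G_D$ of density at least $\delta$. Then $\|L(h)\|\ll m\rho$ for every $h\in G_{D-m}$.
\end{lemma}

\begin{proof}
Put $N=2^k-1$, $c=\lceil\log_p(1/\delta)\rceil$, $m_1=N^2c+1$ and $m=Nm_1$. Fix a non-zero $h\in G_{D-m}$. The set $B$ has density at least $\delta$ in some coset of $hG_m$, so
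\[U_0=\{u\in G_m:uh\in B-B\}\]
has density at least $\delta$ in $G_m$. On $U_0$ we have $\|L(uh)\|\le3\rho$. The span $U$ of $U_0$ has codimension at most $c$, and each of its elements is a sum of $O(m)$ elements of $U_0$. Hence $\|L(uh)\|\ll m\rho$ for all $u\in U$.

For $u\in G_{m_1}$, the conditions $u,u^2,\dots,u^N\in U$ amount to at most $Nc$ equations of degree at most $N$ over $\F_p$. By Chevalley's theorem they have a solution $u\ne0$. In $A[X]$ write
\[\prod_{\emptyset\ne I\subseteq[k]}(X-u^{\otimes I})=\sum_{i=0}^Nc_iX^i.\]
Then
\[\sum_{i=0}^NL(u^ih)\cdot c_i=\sum_I\phi_I\cdot\Big(h^{\otimes I}\sum_{i=0}^Nc_i(u^{\otimes I})^i\Big)=0.\]
Each $c_i$ is a signed sum of $O(1)$ pure tensors whose entries are powers of $u$ of degree at most $m$, and $c_0$ is a single such tensor. By~\eqref{cancel},
\[\|L(h)\|\le\|L(h)\cdot c_0\|+O(m)\ll m+\sum_{i=1}^N\|L(u^ih)\|\ll m\rho.\qedhere\]
\end{proof}

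The second lemma recovers a form from a few of its dilates.

\begin{lemma}\label{coprime}
Let $g_0,\dots,g_k$ be pairwise coprime polynomials of degree $w$, and let $j\ge kw$. Then every $k$-linear form $\phi$ on $R$ satisfies
\[\|\phi\|_{j+w}\le(k+1)^k\max_i\|\phi\cdot g_i^{\otimes k}\|_j.\]
\end{lemma}

\begin{proof}
By partial fractions, and since $j+w\ge(k+1)w$, the identity on $G_{j+w}$ is a sum of linear maps $E_0,\dots,E_k\colon G_{j+w}\to G_{j+w}$ such that the image of $E_i$ consists of multiples of $\prod_{i'\ne i}g_{i'}$. So $\phi$ is the sum of the $(k+1)^k$ forms $\phi(E_{i_1}f_1,\dots,E_{i_k}f_k)$. For each of them choose $i\notin\{i_1,\dots,i_k\}$. All $k$ arguments then lie in $g_iG_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dilates}]
Put $\delta=p^{-r}/(2k)$, and let $m\ll r$ be given by Lemma~\ref{spread} for the density $2^{-k}\delta^{2^k}$. Let $D_j=d-(k-j)m$ for $0\le j\le k$. For each $j\in[k]$, at most $\delta|G_d|\le|S|/(2k)$ elements of $S$ lie in cosets of $G_{D_j}$ in which $S$ has density less than $\delta$. So we may fix $x\in S$ such that $S$ has density at least $\delta$ in $x+G_{D_j}$ for all $j\in[k]$.

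\medskip\noindent\textbf{Step 1. From $S$ to a coset.} Let $\Phi_j(h_1,\dots,h_j)$ be the value at $a=x$ of $\Delta_{h_1}\cdots\Delta_{h_j}(\alpha\cdot a^{\otimes k})$. We show, for $j=k+1,k,\dots,1$, that
\begin{equation}\label{descent}
\|\Phi_j(h_1,\dots,h_j)\|\le r^{O(1)}\qquad\text{for all }h_1,\dots,h_j\in G_{D_{j-1}}.
\end{equation}
The map $a\mapsto a^{\otimes k}$ has degree at most $k$, so $\Phi_{k+1}=0$. Assume~\eqref{descent} for $j+1$ and put $D=D_j$.

The identity $\Delta_{h+h'}=\Delta_h+\Delta_{h'}+\Delta_h\Delta_{h'}$ shows that $\Phi_j$ is additive in each argument on $G_D$, up to an error of rank $r^{O(1)}$. Expanding the tensor powers shows that, as a function of any one argument, $\Phi_j$ has the shape required in Lemma~\ref{spread}.

For at least a proportion $\delta_0=\delta^{2^j}$ of the tuples $(z,h_1,\dots,h_j)\in G_D^{j+1}$, all $2^j$ points $x+z+\omega\cdot h$ lie in $S$. For such a tuple, the $j$-fold derivative at $x+z$ has rank at most $2^{j-1}r$. This derivative equals $\Phi_j(h)+\Phi_{j+1}(h,z)$. Hence $\|\Phi_j\|\le r^{O(1)}$ on a set $B_0\subseteq G_D^j$ of density at least $\delta_0$.

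For $i=1,\dots,j$, let $B_i\subseteq G_D^{j-i}$ consist of those $(h_{i+1},\dots,h_j)$ whose fibre in $B_{i-1}$ has density at least $2^{-i}\delta_0$. By induction, $B_i$ has density at least $2^{-i}\delta_0$. If $\|\Phi_j\|\le r^{O(1)}$ on $G_{D-m}^{i-1}\times B_{i-1}$, then Lemma~\ref{spread}, applied in the $i$th argument, gives such a bound on $G_{D-m}^i\times B_i$. At $i=j$ this is~\eqref{descent}.

\medskip\noindent\textbf{Step 2. From a coset to a subspace.} Let $\Pi$ be the product of the non-zero elements of $G_{k+1}$. A polynomial map of degree at most $k$ sums to zero over an $\F_p$-space of dimension greater than $k$. We apply this to $v\mapsto(vx+\Pi h)^{\otimes k}$ and to $v\mapsto(vx)^{\otimes k}$, and get
\[(\Pi h)^{\otimes k}=-\sum_{0\ne v\in G_{k+1}}v^{\otimes k}\Big(\big(x+(\Pi/v)h\big)^{\otimes k}-x^{\otimes k}\Big).\]
Thus $\alpha\cdot(\Pi h)^{\otimes k}=-\sum_v\Phi_1((\Pi/v)h)\cdot v^{\otimes k}$. Put $d'=D_0-\deg\Pi=d-O(r)$. By~\eqref{descent} for $j=1$ and~\eqref{cancel},
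\begin{equation}\label{alldilates}
\|\alpha\cdot h^{\otimes k}\|\le r^{O(1)}\qquad\text{for all }h\in G_{d'}.
\end{equation}

\medskip\noindent\textbf{Step 3. Recovering $\alpha$.} Let $w=\lfloor(d'-1)/(2k)\rfloor$. If $C$ is large then so is $w$, and there are $k+1$ distinct monic irreducibles of degree $w$. Also $kw\le d/2\le l$. Applying Lemma~\ref{coprime} $2k$ times bounds $\|\alpha\|_{l+2kw}$ by a constant times the largest $\|\alpha\cdot h^{\otimes k}\|_l$ with $\deg h=2kw<d'$. By~\eqref{alldilates} this is at most $r^{O(1)}$. Finally, $G_{l+2kw}$ has codimension $O(r)$ in $G_{d+l}$, and~\eqref{restrict} completes the proof.
\end{proof}

\section{Proof of the M\"obius estimate}

Let $\mathcal O$ be the ring of integers of the unramified extension of $\mathbb Q_p$ with residue field $\F_q$. Let $\Gamma_n$ be the group of polynomials over $\mathcal O$ of degree less than $n$, with its Haar probability measure. It is a free $\Z_p$-module, and $\Gamma_n/p\Gamma_n=G_n$. We identify $\mathbb Q_p/\Z_p$ with the $p$-power torsion of $\T$.

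Let $Q\colon\Gamma_{n+1}\to p^{-E}\Z/\Z$ be a continuous polynomial of degree at most $k$. Its \emph{top form} $T(h_1,\dots,h_k)=\Delta_{h_1}\cdots\Delta_{h_k}Q$ is symmetric and $\Z_p$-multilinear. We say that $Q$ has \emph{type} $(k,\lambda,E)$ if $p^\lambda T=0$. When $\lambda\ge1$, the form $p^{\lambda-1}T$ depends only on the reductions of its arguments. So it equals $\alpha/p$ for a symmetric $k$-linear form $\alpha$ on $G_{n+1}$, which we call the \emph{leading form} for this type. Put
\[S_n(Q)=\ex_{\tilde f\in t^n+\Gamma_n}\mu(f)e(Q(\tilde f)),\]
where $f$ is the reduction of $\tilde f$. We shall prove the following.

\begin{proposition}\label{cover}
For all $k\ge1$, $\lambda\ge0$ and $E\ge0$ there are $c,C>0$ such that $|S_n(Q)|\le C\exp(-n^c)$ for every $Q$ of type $(k,\lambda,E)$.
\end{proposition}

The arithmetic part of the inductive step is the next lemma.

\begin{lemma}\label{vaughan}
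Let $k\ge2$ and $\lambda\ge1$, and let $Q$ have type $(k,\lambda,E)$ and leading form $\alpha$. If $L\ge\max(2,\log n)$ and $|S_n(Q)|\ge\exp(-L)$, then $\prank\alpha\le L^{O(1)}$.
\end{lemma}

\begin{proof}
We first record Weyl's inequality. If $Q'$ is a polynomial of type $(k,\lambda,E)$ on some $\Gamma_j$, with top form $T'$ and leading form $\alpha'$, then $k$ applications of Cauchy--Schwarz give
\begin{equation}\label{weyl}
|\ex e(Q')|^{2^k}\le\ex e(T')=\mathbb P\big(T'(h_1,\dots,h_{k-1},\cdot)=0\big)\le\bias\alpha'.
\end{equation}

Let $u=\lceil L^{C_0}\rceil$, with $C_0$ a large constant. We may assume that $u<n/3$, since $\prank\alpha\ll n$ in any case. Split $\mu=\mu_0+\mu_1$, where $\mu_0$ is supported on degrees at most $u$ and $\mu_1$ on the other degrees. Vaughan's identity, with Dirichlet convolution over monic polynomials, reads
\[\mu=2\mu_0-(\mu_0*\mu_0)*1+\mu_1*(\mu_1*1).\]
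The first term vanishes on $M_n$. The factors in the other two terms are bounded by the divisor function, whose mean square on $M_d$ is at most $(d+1)^3$.

Choose a monic lift $\tilde a$ of each monic $a$. If $a\in M_d$ and $\tilde b\in t^{n-d}+\Gamma_{n-d}$, then $\tilde a\tilde b+pz$, with $z\in\Gamma_n$ uniform, is a uniform monic lift of $ab$. By the pigeonhole principle there are $d$, $z$ and real coefficients $x,y$ of mean square at most $(n+1)^3$ such that
\begin{equation}\label{bilinear}
\Big|\ex_{a\in M_d}\ \ex_{\tilde b\in t^{n-d}+\Gamma_{n-d}}x(a)y(b)e\big(Q(\tilde a\tilde b+pz)\big)\Big|\ge\exp(-O(L)).
\end{equation}
Moreover, either $d\le2u$ and $y=1$, or $u<d\le n/2$. In the second case we have named the two factors so that $a$ has the smaller degree. As a polynomial in $\tilde b$, the function $Q(\tilde a\tilde b+pz)$ has leading form $\alpha_a$ on $G_{n-d}$.

\medskip\noindent\textbf{Case 1: $d\le2u$ and $y=1$.} For some $a$ the inner average in~\eqref{bilinear} has modulus at least $\exp(-O(L))$. By~\eqref{weyl} and Theorem~\ref{rank}, $\prank\alpha_a\le L^{O(1)}$. The space $aG_{n-d}$ has codimension $O(u)$ in $G_{n+1}$, so~\eqref{restrict} applies.

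\medskip\noindent\textbf{Case 2: $u<d\le n/2$.} Two applications of Cauchy--Schwarz remove the coefficients and give
\[\ex_{a,a'\in M_d}\Big|\ex_{\tilde b}e\big(Q(\tilde a\tilde b+pz)-Q(\tilde a'\tilde b+pz)\big)\Big|^2\ge\exp(-O(L)).\]
By~\eqref{weyl}, $\ex_{a,a'}\bias(\alpha_a-\alpha_{a'})\ge\exp(-O(L))$. So for some $a'$ there is a set $S\subseteq G_{d+1}$ of density $\exp(-O(L))$ on which $\bias(\alpha_a-\alpha_{a'})\ge\exp(-O(L))$. By Theorem~\ref{rank} and subadditivity, $S$ satisfies the hypothesis of Theorem~\ref{dilates}, with $d+1$ in place of $d$, with $l=n-d$, and with $r=L^{O(1)}$. The exponent here does not depend on $C_0$, so $d\ge Cr$ when $C_0$ is large. Theorem~\ref{dilates} gives $\prank\alpha\le L^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cover}]
We use induction on $k$, and for fixed $k$ on $\lambda$. Each case is proved for all $E$.

Let $k=1$. If $T$ is non-zero on $p\Gamma_n$, then averaging over the lifts of each $f$ gives $S_n(Q)=0$. Otherwise $e(Q)$ agrees on $t^n+\Gamma_n$ with a constant times an additive character of $f$, and Theorem~\ref{linear} applies. If $k\ge2$ and $\lambda=0$, then $Q$ has type $(k-1,E,E)$ and we are done by induction.

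Now let $k\ge2$ and $\lambda\ge1$. Suppose that $|S_n(Q)|\ge\exp(-n^c)$, where $c$ is small and $n$ is large. By Lemma~\ref{vaughan} and Theorem~\ref{lifting}, the leading form $\alpha$ has a symmetric lift $\tilde\alpha$ on $\Gamma_{n+1}$ of partition rank $\rho\le n^{O(c)}$. Define
\[Q_0(\tilde f)=\frac{\tilde\alpha(\tilde f,\dots,\tilde f)}{k!\,p^\lambda}\in\mathbb Q_p/\Z_p.\]
Its values lie in $p^{-E'}\Z/\Z$, where $E'=\lambda+v_p(k!)$. Since $\tilde\alpha$ is symmetric, the top form of $Q_0$ is $\tilde\alpha/p^\lambda$. The top form of $Q-Q_0$ is therefore killed by $p^{\lambda-1}$.

The decomposition of $\tilde\alpha$ shows that $Q_0$ is a function of $F_1,\dots,F_{2\rho}$ modulo $p^{E'}$, where the $F_i\colon\Gamma_{n+1}\to\Z_p$ are continuous polynomials of degree less than $k$. Fourier expansion on $(\Z/p^{E'})^{2\rho}$ writes $e(Q)$ as a combination of at most $p^{2\rho E'}$ functions
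\[e\Big(Q-Q_0+p^{-E'}\sum_i\xi_iF_i\Big),\]
with coefficients of modulus at most $1$. Each polynomial displayed has type $(k,\lambda-1,\max(E,E'))$. The induction hypothesis gives constants $c',C'$, independent of $c$, such that
\[\exp(-n^c)\le C'p^{2\rho E'}\exp(-n^{c'}).\]
For $c$ small and $n$ large this is false.
\end{proof}

\begin{proof}[Proofs of Theorem~\ref{mobius} and Corollary~\ref{uniform}]
By the last assertion of Theorem~\ref{inverse}, the pullback of $P-P(0)$ to $\Gamma_{n+1}$ has type $(k,k,k)$. So Theorem~\ref{mobius} is a case of Proposition~\ref{cover}. Summing over degrees and leading coefficients shows that $\ex_{f\in G_n}\mu(f)e(P(f))\to0$, uniformly over $P$ of bounded degree. Theorem~\ref{inverse} now gives the corollary.
\end{proof}

\section{Linear equations in irreducible polynomials}\label{secprimes}

We now deduce Theorem~\ref{primes}. Implied constants may depend on the system. Adding a new variable, and that variable as a new form, changes neither side of the formula. So we may assume that $m\ge3$. Put $s=m-1$, $\gamma=8^{-m-1}$ and $\ell=\lfloor\gamma n\rfloor$.

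Let $W$ be the product of the monic irreducibles of degree at most $w$, and put $\kappa=\prod_{\pi\mid W}(1-1/|\pi|)$. We let $n\to\infty$ first and $w\to\infty$ second, and $o(1)$ refers to this double limit. Implied constants do not depend on $w$ unless this is indicated.

Let $\Lambda'$ be the restriction of $\Lambda$ to irreducibles of degree at least $\ell$ and their unit multiples. On $G_{n+O_w(1)}$, the functions $\Lambda$ and $\Lambda'$ are $O_w(n)$ and differ at $O_w(nq^{n/2})$ points. Define
\[\sigma(f)=\sum_{g\mid f,\ g\text{ monic}}\mu(g)\max(\ell-\deg g,0).\]
For $b\in G_{\deg W}$ coprime to $W$, put
\[\Lambda_b(f)=\kappa\Lambda'(Wf+b),\qquad\sigma_b(f)=\kappa\sigma(Wf+b),\qquad\nu_b(f)=\frac\kappa\ell\,\sigma(Wf+b)^2.\]
We have $\sigma=\ell$ on the support of $\Lambda'$. Hence, for large $n$,
\begin{equation}\label{majorant}
0\le\Lambda_b\le(2/\gamma)\nu_b\qquad\text{on }G_{n+O_w(1)}.
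\end{equation}
The first lemma is a function field form of the Goldston--Y\i ld\i r\i m estimate used in~\cite{GTlinear,Le}.

\begin{lemma}\label{sieve}
Let $\phi_1,\dots,\phi_J$, with $J\le8^m$, be a system of finite complexity whose linear parts do not depend on $n$ or $w$. Let each variable range over a group $G_{n'}$ with $n'\ge n/2$. Let each $\vartheta_i$ be $\sigma_{b_i}$ or $\nu_{b_i}$. Then $\ex_x\prod_i\vartheta_i(\phi_i(x))=1+o(1)$, uniformly in the $b_i$ and the constant terms.
\end{lemma}

\begin{proof}
Expand the divisor sums. There is one divisor for each $i$ of \emph{type} $\sigma$ and there are two for each $i$ of \emph{type} $\nu$. Their least common multiple has degree at most $2J\ell\le n/2$, so $x$ is exactly uniform modulo it.

Mark the degrees of the divisors by variables $z_i$, or $z_i$ and $z_i'$. The generating series of the probabilities of divisibility, with the M\"obius signs, is $Z=\prod_\pi Z_\pi$, where
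\[Z_\pi=\sum_{I\subseteq[J]}\mathbb P\big(\pi\mid W\phi_i(x)+b_i\text{ for all }i\in I\big)\prod_{i\in I}(-Y_i).\]
Here $x$ is uniform modulo $\pi$. Writing $j=\deg\pi$, we have $Y_i=z_i^j$ for type $\sigma$ and $Y_i=z_i^j+z_i'^j-(z_iz_i')^j$ for type $\nu$. If $j\le w$ then $Z_\pi=1$. If $j>w$ and $w$ is large, the probability is $|\pi|^{-1}$ for $|I|=1$ and at most $|\pi|^{-2}$ for $|I|\ge2$. Let
\[N_\pi=\prod_{\text{type }\sigma}(1-z_i^j/|\pi|)\prod_{\text{type }\nu}\frac{(1-z_i^j/|\pi|)(1-z_i'^j/|\pi|)}{1-(z_iz_i')^j/|\pi|}.\]
On the polydisc of radius $q^{1/(8J)}$ we have $Z_\pi/N_\pi=1+O(|\pi|^{-3/2})$ for $j>w$. So $H=\prod_\pi Z_\pi/N_\pi$ is holomorphic and $O_w(1)$ there, and $H(1,\dots,1)=\kappa^{-J}(1+O(q^{-w/2}))$. The identity $\prod_\pi(1-z^{\deg\pi}/|\pi|)=1-z$ gives
\[Z=H\prod_{\text{type }\sigma}(1-z_i)\prod_{\text{type }\nu}\frac{(1-z_i)(1-z_i')}{1-z_iz_i'}.\]

The weight $\max(\ell-j,0)$ is the coefficient of $z^{\ell-1}$ in $z^j(1-z)^{-2}$. The coefficient of $z^az'^{a'}$ in $\big((1-z)(1-z')(1-zz')\big)^{-1}$ is $\min(a,a')+1$. If $h_{\mathbf j}$ are the Taylor coefficients of $H$, the required average therefore equals
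\[\kappa^J\sum_{\mathbf j}h_{\mathbf j}\prod_{\text{type }\sigma}1_{j_i<\ell}\prod_{\text{type }\nu}\max\Big(1-\frac{\max(j_i,j_i')}\ell,0\Big).\]
The $h_{\mathbf j}$ decay geometrically, uniformly for fixed $w$. So as $n\to\infty$ this differs from $\kappa^JH(1,\dots,1)$ by a quantity tending to zero.
\end{proof}

\begin{proposition}\label{mangoldt}
If $N=n+O_w(1)$, then $\|\Lambda_b-1\|_{\U^s(G_N)}=o(1)$, uniformly in $b$.
\end{proposition}

\begin{proof}
Expanding the norms and using Lemma~\ref{sieve} gives $\|\sigma_b-1\|_{\U^s}=o(1)$ and $\|\nu_b-1\|_{\U^{2s}}=o(1)$.

Put $N'=N+\deg W$. For non-constant $F$ we have $\Lambda(F)=\sum_{g\mid F}\mu(g)(\ell-\deg g)$, so
\[\Lambda(F)-\sigma(F)=\sum_{g\mid F,\ \deg g>\ell}\mu(g)(\ell-\deg g).\]
Let $P'$ be a polynomial of degree less than $s$ on $G_{N'}$. Write $F=gg'$, fix $g'$ and the degree of $g$, and apply Theorem~\ref{mobius} to the sum over $g$. This gives
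\begin{equation}\label{tail}
\Big|\ex_{F\in G_{N'}}(\Lambda-\sigma)(F)e(P'(F))\Big|\ll_wn^2\exp(-\ell^c),
\end{equation}
the constant polynomials $F$ being negligible.

The quotient of $F$ on division by $W$ is linear in $F$, and the condition $F\equiv b\pmod W$ can be detected by additive characters. So~\eqref{tail} implies that $\ex_{f\in G_N}(\Lambda_b-\sigma_b)(f)e(P(f))\to0$ as $n\to\infty$, uniformly over $P$ of degree less than $s$. Hence $\Lambda_b-1$ has correlation $o(1)$ with all these phases.

By~\eqref{majorant} and Theorem~\ref{model}, there is $g_0\colon G_N\to[0,1]$ with $\|(\gamma/2)\Lambda_b-g_0\|_{\U^s}=o(1)$. The bounded function $g_0-\gamma/2$ then has correlation $o(1)$ with all phases of degree less than $s$. By Theorem~\ref{inverse} its $\U^s$ norm is $o(1)$, and the triangle inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{primes}]
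\textbf{Step 1. Passing to residue classes.} Each $\psi_i$ takes any given value with probability at most $q^{-n}$, so we may replace $\Lambda$ by $\Lambda'$. Put $n'=n-\deg W$ and write the variable as $Wx+x_0$, with $x\in G_{n'}^d$ and $x_0\in G_{\deg W}^d$. Then
\[\psi_i(Wx+x_0)=W\phi_i(x)+b_i,\]
where $b_i\in G_{\deg W}$, $\dot\phi_i=\dot\psi_i$ and $\deg\phi_i(0)=O(1)$. All values $\phi_i(x)$ lie in $G_N$ for some $N=n'+O(1)$.

For large $n$, only those $x_0$ for which every $b_i$ is coprime to $W$ contribute. Their proportion is $\kappa^m\prod_{\pi\mid W}\beta_\pi$. It is therefore enough to show that $\ex_x\prod_i\Lambda_{b_i}(\phi_i(x))=1+o(1)$. By telescoping and relabelling, it suffices to prove that
\[I_1=\ex_x\prod_{i=1}^mg_i(\phi_i(x))=o(1),\]
where $g_1=\Lambda_{b_1}-1$ and each other $g_i$ is $\Lambda_{b_i}$ or $1$. By~\eqref{majorant}, $|g_i|\ll\vartheta_i$, where now $\vartheta_i=(1+\nu_{b_i})/2$. Expanding products shows that Lemma~\ref{sieve} holds for these functions too.

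\medskip\noindent\textbf{Step 2. Cauchy--Schwarz.} The field $\F_q(t)$ is infinite and the system has finite complexity. So for each $j\in[m]$ there is $v_j\in R^d$ such that $c_{ij}=\dot\psi_i(v_j)$ vanishes exactly when $i=j$. We replace $x$ by $x+\sum_jy_jv_j$, with each $y_j$ uniform in $G_{n'-C_1}$ for a suitable constant $C_1$. This does not alter the distribution of $x$, and the $i$th form now involves every $y_j$ except $y_i$.

We duplicate $y_2,\dots,y_m$ in turn. For a tuple $\omega$ of zeros and ones, let $\phi_i^\omega$ be the $i$th form with each duplicated variable $y_j$ replaced by $y_j^{(\omega_j)}$. For $1\le j\le m$ put
\[I_j=\ex\prod_{i=1\text{ or }i>j}\ \prod_{\omega\in\{0,1\}^{\{2,\dots,j\}}}g_i(\phi_i^\omega)\ \prod_{2\le i\le j}\ \prod_{\omega\in\{0,1\}^{\{2,\dots,j\}\setminus\{i\}}}\vartheta_i(\phi_i^\omega).\]
The forms here make up a system of finite complexity. Those with different $i$ are distinguished by their dependence on $x$, and those with the same $i$ by their dependence on the $y$'s.

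The factors $g_{j+1}(\phi_{j+1}^\omega)$ do not involve $y_{j+1}$. We bound them by $\vartheta_{j+1}$ and apply Cauchy--Schwarz in the other variables, with this weight. By Lemma~\ref{sieve} the weight has mean $1+o(1)$, so $|I_j|^2\ll I_{j+1}$. It remains to show that $I_m=o(1)$.

\medskip\noindent\textbf{Step 3. Removing the weights.} Write $I_m=\ex\,\Omega\prod_\omega g_1(\phi_1^\omega)$, where $\Omega$ is the product of the factors $\vartheta_i$. The forms $\phi_1^\omega$ do not involve $y_1$, while all the forms in $\Omega$ do. Expanding the square and applying Lemma~\ref{sieve} three times gives
\[\ex\prod_\omega\vartheta_1(\phi_1^\omega)\Big(\ex_{y_1}\Omega-1\Big)^2=o(1).\]
By Cauchy--Schwarz, $I_m=\ex\prod_\omega g_1(\phi_1^\omega)+o(1)$. The last average equals
\[\ex_{z\in Z}\ \ex_{h_2\in H_2,\dots,h_m\in H_m}\ \prod_{\omega\in\{0,1\}^s}g_1(z+\omega\cdot h),\qquad Z=\phi_1(G_{n'}^d),\quad H_j=c_{1j}G_{n'-C_1}.\]
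The $H_j$ are subgroups of bounded index in $G_N$, and $Z$ is a coset of such a subgroup. Expand their indicator functions in characters, and absorb the characters into the functions at the vertices $z$ and $z+h_j$. As $s\ge2$, this does not change the $\U^s$ norms of those functions. The Gowers--Cauchy--Schwarz inequality bounds the average by $O(\|g_1\|_{\U^s(G_N)}^{2^s})$, which is $o(1)$ by Proposition~\ref{mangoldt}.
\end{proof}

\section{Concluding remarks}

Three steps keep Theorem~\ref{mobius} from having a power saving: Theorem~\ref{rank}, the factor $m$ in Lemma~\ref{spread}, and Theorem~\ref{lifting}. Chen and Ye~\cite{CY} have recently obtained a linear bound in the first of these. We expect that the other two losses can also be avoided.

\begin{conjecture}
For all $q$ and $k$ there is $c>0$ such that the average in Theorem~\ref{mobius} is $O(q^{-cn})$.
\end{conjecture}

Theorem~\ref{mobius} does not use the inverse theorem for the Gowers norms. Any quantitative form of Theorem~\ref{inverse} can therefore be combined with it to give a rate in Corollary~\ref{uniform}. A useful rate in Theorem~\ref{primes} would also need more care in the transference argument.

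\begin{question}
For every fixed $q$ and every system of finite complexity, does Theorem~\ref{primes} hold with error $O(\exp(-n^c))$ for some $c>0$?
\end{question}

\end{document}
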